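\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\per}{\operatorname{per}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}

\title{The Approximation Threshold for $\operatorname{per}(I-\lambda A)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If $A$ is stochastic, then $\per(I-A)$ is nonnegative, although its terms
have both signs. We give a fully polynomial randomized approximation scheme
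(FPRAS) for this permanent when $A$ is reversible. Equivalently, the
permanent of the Laplacian of an arbitrary weighted graph has an FPRAS. The
result is sharp: for fixed rational $\lambda$ and reversible $A$, the
quantity
\[
\per(I-\lambda A)
\]
has an FPRAS if $\lambda\le1$ and is NP-hard to approximate if $\lambda>1$.
The algorithm extends to every coefficient of the permanental polynomial of a
Hermitian diagonally dominant matrix. For an arbitrary stochastic matrix and
$0\le\lambda<1$, its running time is polynomial in $1/(1-\lambda)$.
\end{abstract}

\section{Introduction}

The permanent of a square matrix $X=(x_{ij})$ of order $n$ is the sum
\[
\per X=\sum_{\pi\in S_n}\prod_{i=1}^n x_{i,\pi(i)}.
\]
A row-stochastic matrix $A$ is \textbf{reversible} if
$d_ia_{ij}=d_ja_{ji}$ for some positive numbers $d_i$. In that case
$\diag(d)(I-A)$ is the Laplacian of a weighted graph, and every Laplacian
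without isolated vertices arises in this way. Symmetric doubly stochastic
matrices are examples. We ask whether $\per(I-A)$ can be computed efficiently
to a prescribed relative error.

Brualdi and Newman \cite{BN} proved that $\per(I-A)\ge0$ for every stochastic
$A$. Kim and Roush \cite{KR} explained the sign by the identity
\[
\per(I-A)=\E\bigl[2^{c(F)}\mathbf 1\{\text{every cycle of $F$ is even}\}\bigr],
\tag{1.1}
\]
where $F$ is the random map with independent values $\Pr(F(i)=j)=a_{ij}$, and
$c(F)$ is its number of cycles. Lavi \cite{Lavi} recently used (1.1) to prove
their conjecture on the maximum of $\per(I-A)$ over doubly stochastic matrices
of odd order. The extreme values are thus known. Our subject is the value at a
given matrix. For Laplacians, this value and the permanental polynomial have
been studied as graph invariants since \cite{MRW,BG}. Exact evaluation is
\#P-hard (Remark 6.2).

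Jerrum, Sinclair and Vigoda \cite{JSV} gave an FPRAS for the permanent of a
nonnegative matrix. After a change of signs, this covers Laplacians of
bipartite graphs. No such change is available when the graph has an odd cycle.
Positive semidefiniteness does not suffice either: permanents of such matrices
can be approximated within a simply exponential factor \cite{AGOS}, but have no
FPRAS unless $\mathrm{NP}=\mathrm{RP}$ \cite{Meiburg,ENO}. Barvinok gave an
FPRAS when all eigenvalues lie in $[1,2]$ \cite{BarPD}. The closest earlier
result is his quasi-polynomial algorithm for $\per(I+B)$, where $B$ is complex,
$\sum_j|b_{ij}|\le1-\delta$ for every $i$, and $\delta>0$ is fixed
\cite{BarDD}. The exponent in its running time grows without bound as
$\delta\to0$, and Laplacians correspond to $\delta=0$.

We show that this boundary case is tractable, and that tractability ends
there. Input matrices have rational real and imaginary parts. To
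\emph{approximate} a number means to return it within a factor
$e^{\pm\varepsilon}$ with probability at least $3/4$, where
$0<\varepsilon<1$. An FPRAS does so in time polynomial in the input size and
$1/\varepsilon$.

\begin{theorem}[approximation threshold]
Fix a rational number $\lambda$, and let the input $A$ range over reversible
stochastic matrices. If $\lambda\le1$, then $\per(I-\lambda A)$ has an FPRAS.
If $\lambda>1$, then computing it within a factor of $2$ is NP-hard, even when
$A$ has zero diagonal and the permanent is positive. Thus, unless
$\mathrm{NP}=\mathrm{RP}$,
\[
\boxed{\per(I-\lambda A)\text{ has an FPRAS}\iff\lambda\le1.}
\tag{1.2}
\]
\end{theorem}

Call a Hermitian matrix $H$ \textbf{diagonally dominant} if
$h_{ii}\ge\sum_{j\ne i}|h_{ij}|$ for every $i$. Equality is allowed in every
row.

\begin{theorem}[Hermitian matrices]
For Hermitian diagonally dominant matrices $H$, there is an FPRAS for $\per H$
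and for every coefficient of $\per(zI+H)$. This includes all Laplacians of
weighted graphs. For each fixed $\gamma>0$, computing $\per H$ within a factor
of $2$ is NP-hard for real positive definite matrices satisfying
$\sum_{j\ne i}|h_{ij}|\le(1+\gamma)h_{ii}$ for every $i$.
\end{theorem}

Both algorithms come from the next theorem, which requires no symmetry.

\begin{theorem}[polynomial dependence on the margin]
Let $B$ be a complex matrix whose principal subpermanents are real, and
suppose that $\sum_j|b_{ij}|\le1-\delta$ for every $i$, where $\delta>0$.
Then $\per(I+B)$ is positive and can be approximated in time polynomial in the
input size, $1/\varepsilon$, and $1/\delta$.
\end{theorem}

Theorem 1.3 applies to $B=-\lambda A$ for every stochastic $A$ and
$0\le\lambda<1$. We do not obtain an FPRAS for all nonreversible matrices at
$\lambda=1$; see Corollary 6.1 and Remark 6.3.

The algorithm starts from (1.1). The permanent is an expectation
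\[
\E\prod_{C\text{ a cycle of }F}(1+\sigma_C),
\qquad -1\le\sigma_C\le1.
\tag{1.3}
\]
A factor of at most one is an acceptance probability, and cycle popping can
handle it. The factors above one are the obstacle, since their product can
have exponentially large relative variance. We therefore replace every
positive $\sigma_C$ by $t\sigma_C$ and leave the other weights alone. This
gives a polynomial in $t$ that we can estimate for $-1\le t\le0$, and whose
value we want at $t=1$.

The main step is to show that this polynomial has no zero in the disk
\[
|t-\tfrac12|\le1.
\tag{1.4}
\]
The disk contains both $0$ and $1$ in its interior, and it does not shrink as
$\delta\to0$. Hence the logarithm at $t=1$ can be extrapolated from
logarithmically many values at $t\le0$. Extrapolation magnifies the sampling
error exponentially in the number of values, and therefore only polynomially.

Section 2 sets up the expansion (1.3). Sections 3--5 treat the zero-free
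region, the sampler, and the extrapolation. Section 6 assembles the
algorithms, and Section 7 proves hardness.

\section{Maps, cycles, and weights}

Write $[n]=\{1,\ldots,n\}$, let $X[U]$ be the principal submatrix of $X$ on
$U$, and abbreviate $U\setminus\{v\}$ to $U-v$. Let $P=(p_{ij})$ be a
nonnegative matrix with row sums at most $1-\delta$, where $0\le\delta\le1$.
Choose a random map $F:[n]\to[n]\cup\{0\}$ with independent values
\[
\Pr(F(i)=j)=p_{ij},
\qquad
\Pr(F(i)=0)=1-\sum_jp_{ij}\ge\delta.
\]

A \textbf{cycle} $C$ is a cyclic permutation of a nonempty set
$V(C)\subseteq[n]$; loops are allowed. Put
$p(C)=\prod_{i\in V(C)}p_{i,C(i)}$. Given a complex weight $s_C$ for each
cycle, define
\[
Z_U(s)=\sum_{\mathcal C}\prod_{C\in\mathcal C}s_Cp(C),
\qquad Z(s)=Z_{[n]}(s),
\tag{2.1}
\]
where $\mathcal C$ runs over all families of vertex-disjoint cycles in $U$,
including the empty family.

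\begin{proposition}[weighted map expansion]
For every $U\subseteq[n]$,
\[
Z_U(s)=\E\prod_{\substack{C\text{ a cycle of }F\\V(C)\subseteq U}}(1+s_C).
\tag{2.2}
\]
\end{proposition}

\begin{proof}
Expand the product. Distinct cycles of a map are vertex-disjoint, and all
members of a given disjoint family $\mathcal C$ are cycles of $F$ with
probability $\prod_{C\in\mathcal C}p(C)$.
\end{proof}

At most one cycle of $F$ passes through a given vertex, and $F$ sends all of
$U$ to $0$ with probability at least $\delta^{|U|}$. Therefore (2.2) gives
\[
\delta^{|U|}\le Z_U(s)\le2Z_{U-v}(s)
\qquad\text{if $v\in U$ and all }s_C\in[-1,1],
\tag{2.3}
\]
and
\[
|Z_U(s)|\le3^{|U|}
\qquad\text{if all }|s_C|\le2.
\tag{2.4}
\]

\begin{lemma}[permanents as cycle sums]
Suppose that $B$ has real principal subpermanents and that
$|b_{ij}|\le p_{ij}$. Put $b(C)=\prod_{i\in V(C)}b_{i,C(i)}$ and
\[
\sigma_C=\frac{\re b(C)}{p(C)}\in[-1,1],
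\tag{2.5}
\]
with $\sigma_C=0$ if $p(C)=0$. Then $\per(I+B)[U]=Z_U(\sigma)$ for every $U$.
\end{lemma}

\begin{proof}
Let $\beta(S)$ be the sum of $b(C)$ over the cycles with $V(C)=S$. Decomposing
permutations into cycles shows that $\per B[S]$ is the sum of
$\prod_r\beta(S_r)$ over all set partitions $\{S_r\}$ of $S$. By induction on
$|S|$, every $\beta(S)$ is real. Hence
$\beta(S)=\sum_{V(C)=S}\sigma_Cp(C)$. Now substitute into
$\per(I+B)[U]=\sum_{S\subseteq U}\per B[S]$.
\end{proof}

For $B=-A$ and $P=A$, these two statements give the Kim--Roush identity
(1.1). Throughout Sections 3--5 we assume that $\delta>0$.

\section{The zero-free region}

Let $D_U$ be the value of $Z_U$ when every weight is $-1$. By (2.2), it is the
probability that $F$ has no cycle in $U$. In particular,
\[
\delta^{|U|}\le D_U\le1.
\tag{3.1}
\]
The sum (2.1) is an independence polynomial, and the positivity of all $D_U$
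implies that it has no zero with all $|s_C|\le1$; compare Shearer
\cite{Shearer} and Scott and Sokal \cite{SS}. The permanent lies on the
boundary of that polydisk. We need additional room around the positive
weights. We obtain it by confining ratios of partition functions to a sector.
Related invariant-region arguments for the hard-core model appear in
\cite{PR,BC}.

Define
\[
\mathcal S=\{x+iy:|y|\le x\},
\qquad
\mathcal D=\operatorname{conv}\bigl(\{-1\}\cup\{s:|s-\tfrac12|\le1\}\bigr).
\]
The sector $\mathcal S$ is a closed convex cone, and $\mathcal S\setminus\{0\}$
is closed under inversion. We write $\Log$ for the principal logarithm.

\begin{lemma}[sector inclusions]
If $\zeta\in\mathcal S$ and $s\in\mathcal D$, then
\[
\Log(1+\zeta)\in\mathcal S
\qquad\text{and}\qquad
1+se^{-\zeta}\in\mathcal S.
\tag{3.2}
\]
\end{lemma}

\begin{proof}
For $\zeta\ne0$, the first inclusion follows from
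$\Log(1+\zeta)=\int_0^1(\zeta^{-1}+t)^{-1}\,dt$.

By convexity, it suffices to prove the second inclusion for $s=-1$ and for
$|s-\frac12|\le1$. A number $w$ lies in $\mathcal S$ exactly when
$\re((1\pm i)w)\ge0$ for both signs. Writing $\zeta=x+iy$, we must show that
\[
e^x+\re\bigl((1\pm i)se^{-iy}\bigr)\ge0.
\tag{3.3}
\]
We have $e^x\ge1+|y|+y^2/2$ and
\[
1-|y|-\frac{y^2}2\le\re\bigl((1\pm i)e^{-iy}\bigr)=\cos y\pm\sin y\le1+|y|.
\]
The upper bound proves (3.3) for $s=-1$. If $|s-\frac12|\le1$, the lower bound
shows that the left side of (3.3) is at least
\[
1+|y|+\frac{y^2}2+\frac12\left(1-|y|-\frac{y^2}2\right)-\sqrt2
\ge\frac32-\sqrt2>0.
\qedhere
\]
\end{proof}

\begin{theorem}[sector theorem]
Suppose that $s_C\in\mathcal D$ for every cycle, and put $q_U=Z_U(s)/D_U$.
Then every $q_U$ is nonzero, and
\[
\frac{q_U}{q_{U-v}}\in1+\mathcal S
\qquad(v\in U\subseteq[n]).
\tag{3.4}
\]
\end{theorem}

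\begin{proof}
We use induction on $|U|$, starting from $q_\varnothing=1$. In the following
sums, $C$ runs over the cycles in $U$ through $v$, and $U-C$ means
$U\setminus V(C)$. Splitting (2.1) according to the cycle through $v$ gives
\[
D_Uq_U=D_{U-v}q_{U-v}+\sum_Cs_Cp(C)D_{U-C}\,q_{U-C}.
\tag{3.5}
\]
The same identity with all weights equal to $-1$ reads
\[
D_{U-v}=D_U+\sum_Cp(C)D_{U-C}.
\tag{3.6}
\]

Remove the vertices of $V(C)-v$ from $U-v$ one at a time. By induction and the
first inclusion in (3.2), the logarithm of each successive ratio lies in
$\mathcal S$. Hence $q_{U-C}=e^{-\zeta_C}q_{U-v}$ for some
$\zeta_C\in\mathcal S$. Equations (3.5) and (3.6) now yield
\[
\frac{q_U}{q_{U-v}}
=1+\sum_C\frac{p(C)D_{U-C}}{D_U}\bigl(1+s_Ce^{-\zeta_C}\bigr).
\tag{3.7}
\]
The coefficients in this sum are nonnegative. The second inclusion in (3.2)
therefore proves (3.4), and $q_U\ne0$ follows.
\end{proof}

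The coefficients in (3.7) can be very large when $\delta$ is small. Their size
plays no role because $\mathcal S$ is a cone. This is why the region
$\mathcal D$ does not depend on $\delta$.

\begin{corollary}[a bounded logarithm]
If all $s_C\in\mathcal D$, then
\[
\mathcal L(s)=\log D_{[n]}+\sum_{v=1}^n\Log\frac{q_{[v]}}{q_{[v-1]}}
\tag{3.8}
\]
is a logarithm of $Z(s)$. It is real for real weights, and
$|\mathcal L(s)|\le3n\log(3/\delta)$.
\end{corollary}

\begin{proof}
The first two assertions follow from (3.4). The sum in (3.8) lies in
$\mathcal S$, so its modulus is at most $\sqrt2$ times its real part. That
real part is $\log(|Z(s)|/D_{[n]})\le n\log(3/\delta)$, by (2.4) and (3.1).
Finally, $|\log D_{[n]}|\le n\log(1/\delta)$.
\end{proof}

\section{Cycle popping for nonpositive weights}

In this section and the next, $P$ is rational, and real cycle weights are
rational numbers that can be computed from $C$ in polynomial time.

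Suppose that all $s_C\in[-1,0]$. Give each vertex $v$ the label
$(F(v),\xi_v)$, where the $\xi_v$ are uniform on $[0,1]$ and all choices are
independent. Call a cycle $C$ of $F$ \textbf{rejected} if $\xi_v<-s_C$ for the
least vertex $v$ of $C$. Let $G_U$ be the event that $U$ contains no rejected
cycle. It depends only on the labels in $U$, and (2.2) gives
\[
\Pr(G_U)=Z_U(s).
\tag{4.1}
\]

The following sampler is Wilson's cycle popping \cite{Wilson}, with the
acceptance step of Kassel and Kenyon \cite{KK}. It is an instance of partial
rejection sampling \cite{GJL}. We include the standard proof.

\begin{lemma}[cycle popping]
Draw the labels in $U$. As long as $U$ contains rejected cycles, redraw all
labels on those cycles. The expected number of labels drawn is at most
$|U|/\delta$, and the final labels have the original distribution conditioned
on $G_U$.
\end{lemma}

\begin{proof}
A vertex with $F(v)=0$ is never redrawn, and each draw has this outcome with
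probability at least $\delta$. This proves the first assertion.

For the second, give each vertex an infinite stack of independent labels.
Fix a history of positive probability, meaning the full sequence of families
of cycles that are redrawn. The history determines which stack entries are
discarded and which entry of each stack is final.

Take stacks that produce this history, and replace their final entries by any
labels satisfying $G_U$. Remove the prescribed families from the new stacks in
order. Each prescribed cycle uses only discarded entries, so it is present and
rejected at its prescribed stage. Suppose that an additional rejected cycle is
present at some stage. It must use a final entry, since otherwise it would have
been present and rejected with the old stacks. No prescribed cycle uses a final
entry, and distinct cycles of a map are disjoint. Hence the additional cycle
survives every later removal. This contradicts $G_U$.

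The history is therefore unchanged by the replacement. Thus the event that it
occurs is the product of an event on the discarded entries and the event $G_U$
on the final entries. The final labels have the required distribution
conditionally on each history, and hence unconditionally.
\end{proof}

Each $\xi_v$ is tested at most once, since an accepted cycle never changes and
a rejected cycle is discarded. The sampler can therefore be run with coins of
rational bias.

\begin{proposition}[estimation for nonpositive weights]
Suppose that all $s_C\in[-1,0]$, and let $0<\eta,\alpha<1$. With probability at
least $1-\alpha$, one can compute $\log Z(s)$ within additive error $\eta$. The
expected time is polynomial in the input size, $1/\delta$, $1/\eta$, and
$\log(1/\alpha)$.
\end{proposition}

\begin{proof}
Since $G_{[v]}\subseteq G_{[v-1]}$, equation (4.1) gives
\[
Z(s)=\prod_{v=1}^nr_v,
\qquad
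r_v=\Pr(G_{[v]}\mid G_{[v-1]})\ge\Pr(F(v)=0)\ge\delta.
\]
To run a trial with success probability $r_v$, apply Lemma 4.1 to $[v-1]$, draw
a fresh label for $v$, and test $G_{[v]}$. By Hoeffding's inequality,
$O((n/\eta\delta)^2\log(2n/\alpha))$ trials for each $v$ estimate all the $r_v$
within $\eta\delta/(4n)$, with probability at least $1-\alpha$. Each $\log r_v$
is then determined within $\eta/(2n)$. Add these logarithms, rounding with total
error at most $\eta/2$.
\end{proof}

\section{Extrapolation from noisy values}

Barvinok's interpolation method \cite{BarBook} continues the logarithm of a
partition function across a zero-free region, using exact derivatives at an
easy point. We use estimated values along an interval instead. The required
stability bound is classical in approximation theory; sharp versions are given
by Demanet and Townsend \cite{DT}.

\begin{lemma}[stable extrapolation]
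Let $g$ be holomorphic near the closed unit disk, with $|g|\le R$ on that disk.
For $k\ge1$ and $0\le j\le k$, put
\[
u_j=-\frac j{20k},
\qquad
\ell_j=\prod_{i\ne j}\frac{4/5-u_i}{u_j-u_i}.
\]
Then
\[
\Bigl|g(4/5)-\sum_{j=0}^k\ell_jg(u_j)\Bigr|\le5R\left(\frac{17}{19}\right)^{k+1}
\qquad\text{and}\qquad
\sum_{j=0}^k|\ell_j|\le93^k.
\tag{5.1}
\]
\end{lemma}

\begin{proof}
Let $Q(u)=\prod_j(u-u_j)$. By the residue theorem,
\[
g(4/5)-\sum_j\ell_jg(u_j)
=\frac1{2\pi i}\oint_{|u|=1}\frac{Q(4/5)\,g(u)}{Q(u)\,(u-4/5)}\,du.
\]
We have $|Q(4/5)|\le(17/20)^{k+1}$. On the contour, $|Q(u)|\ge(19/20)^{k+1}$
and $|u-4/5|\ge1/5$. This gives the first bound. For the second,
\[
\sum_j|\ell_j|\le\sum_j\frac{(17k)^k}{j!\,(k-j)!}
=\frac{(34k)^k}{k!}\le(34e)^k\le93^k.
\qedhere
\]
\end{proof}

\begin{theorem}[arbitrary signs]
If all $\sigma_C\in[-1,1]$, then $Z(\sigma)$ can be approximated in time
polynomial in the input size, $1/\delta$, and $1/\varepsilon$.
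\end{theorem}

\begin{proof}
Define
\[
s_C(t)=\begin{cases}\sigma_C,&\sigma_C\le0,\\ t\sigma_C,&\sigma_C>0,\end{cases}
\qquad
\varphi(u)=\frac{3u}{4-2u}=\frac12+\frac{2u-1}{2-u}.
\]
The map $\varphi$ sends the closed unit disk onto the disk (1.4). It sends
$4/5$ to $1$ and $[-1,0]$ onto $[-\frac12,0]$. The disk (1.4) is convex and
contains $0$, and $[-1,0]\subseteq\mathcal D$. Hence
$s_C(\varphi(u))\in\mathcal D$ whenever $|u|\le1$.

Put $g(u)=\mathcal L(s(\varphi(u)))$. By Theorem 3.2, the ratios in (3.8) are
rational functions of $u$ that have no pole in the closed unit disk and have
real part at least one there. Thus $g$ is holomorphic near that disk. Corollary
3.3 gives
\[
|g|\le R:=3n\log(3/\delta),
\qquad
g(4/5)=\log Z(\sigma).
\]

Choose $k=O(\log(R/\varepsilon))$ with $5R(17/19)^{k+1}\le\varepsilon/3$, and
set
\[
\eta=\frac{\varepsilon}{3\cdot93^k}.
\]
Then $1/\eta$ is polynomial in $R/\varepsilon$. At each node $u_j$, all the
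weights $s_C(\varphi(u_j))$ are rational and lie in $[-1,0]$. Proposition 4.2
supplies numbers $y_j$ such that, with probability at least $7/8$,
\[
|y_j-g(u_j)|\le\eta\qquad(0\le j\le k).
\]
On this event, (5.1) gives
\[
\Bigl|\log Z(\sigma)-\sum_j\ell_jy_j\Bigr|\le\frac{2\varepsilon}3.
\]
Output $\exp(\sum_j\ell_jy_j)$, rounded within a factor $e^{\pm\varepsilon/3}$.
To obtain a worst-case time bound, stop after eight times the bound on the
expected running time. This adds at most $1/8$ to the failure probability.
\end{proof}

The degree of the resulting polynomial is large, and we have not tried to
reduce it.

\section{Proofs of the approximation results}

\begin{proof}[Proof of Theorem 1.3]
Choose rational numbers $p_{ij}$ with
$|b_{ij}|\le p_{ij}\le|b_{ij}|+\delta/(2n)$. The row sums of $P$ are at most
$1-\delta/2$, and the weights (2.5) are rational and computable in polynomial
time. By Lemma 2.2, $\per(I+B)=Z(\sigma)$. This is positive by (2.3), and
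Theorem 5.2 approximates it.
\end{proof}

To reach the boundary $\delta=0$, we use an inequality of Marcus
\cite{Marcus}: if $H$ is Hermitian positive semidefinite and $v\in U$, then
\[
\per H[U]\ge h_{vv}\per H[U-v]\ge0.
\tag{6.1}
\]

\begin{proof}[Proof of the FPRAS for $\per H$ in Theorem 1.2]
A Hermitian diagonally dominant matrix is positive semidefinite. If some
$h_{vv}=0$, then row $v$ vanishes and $\per H=0$. Otherwise let $\Delta$ be the
diagonal part of $H$, and put $\delta=\varepsilon/(2n)$. Expanding along the
diagonal gives
\[
\per(H+\delta\Delta)
=\sum_{S\subseteq[n]}\delta^{|S|}\Bigl(\prod_{v\in S}h_{vv}\Bigr)
\per H[[n]\setminus S].
\]
Repeated use of (6.1) shows that
\[
\per H\le\per(H+\delta\Delta)\le(1+\delta)^n\per H\le e^{\varepsilon/2}\per H.
\tag{6.2}
\]
Write
\[
H+\delta\Delta=(1+\delta)\Delta(I+B),
\qquad
B=\frac{\Delta^{-1}(H-\Delta)}{1+\delta}.
\]
The principal subpermanents of $B$ are real, because $H-\Delta$ is Hermitian.
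The absolute row sums of $B$ are at most $1/(1+\delta)\le1-\delta/2$. Apply
Theorem 1.3 with accuracy $\varepsilon/2$, and use (6.2).
\end{proof}

\begin{proof}[Proof of Theorem 1.1 for $\lambda\le1$]
For $\lambda\le0$, the matrix $I-\lambda A$ is nonnegative and \cite{JSV}
applies. Suppose that $0<\lambda\le1$. Positive rational numbers $d_i$ with
$d_ia_{ij}=d_ja_{ji}$ can be computed along a spanning forest of the support of
$A$. The matrix $H=\diag(d)(I-\lambda A)$ is symmetric and diagonally dominant,
and $\per(I-\lambda A)=\per H/\prod_id_i$.
\end{proof}

\begin{proof}[Proof of the FPRAS for the coefficients in Theorem 1.2]
After deleting zero rows and columns, assume that all $h_{vv}>0$. Write
\[
w(S)=\per H[S],\qquad c_k=\sum_{|S|=k}w(S),\qquad
\per(zI+H)=\sum_{k=0}^nc_kz^{n-k}.
\]
We know $c_0=1$ and can approximate $c_n$, so fix $0<k<n$. For rational $x>0$,
consider the probability distribution
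\[
\nu_x(S)=\frac{x^{|S|}w(S)}{\per(I+xH)}.
\]
For $T\subseteq U$, the sum of $x^{|S|}w(S)$ over $T\subseteq S\subseteq U$ is
the permanent of the matrix obtained from $xH[U]$ by adding $1$ to the diagonal
entries outside $T$. That matrix is Hermitian and diagonally dominant. Deciding
the elements one at a time, as in \cite{JVV}, we can therefore sample from
$\nu_x$ in polynomial time, with any inverse-polynomial error in total
variation. It remains to find an $x$ for which the event $|S|=k$ is not too
rare.

Equations (6.1) and (2.3), the latter applied through Lemma 2.2 to
$B=\Delta^{-1}(H-\Delta)$ with $p_{ij}=|b_{ij}|$, give
\[
h_{vv}w(S-v)\le w(S)\le2h_{vv}w(S-v)\qquad(v\in S).
\tag{6.3}
\]
In particular, every $c_j$ is positive. If $|S|=j+1$ and $|T|=j-1$, choose
$v\in S\setminus T$. Then $w(S)w(T)\le2w(S-v)w(T\cup\{v\})$. Each pair on the
right arises at most $n$ times, so
\[
c_{j-1}c_{j+1}\le2n\,c_j^2.
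\tag{6.4}
\]

Brenner \cite{Brenner} proved that a complex matrix $X$ with
$|x_{ii}|>\sum_{j\ne i}|x_{ij}|$ for all $i$ has nonzero permanent. Thus
$\per(zI+H)\ne0$ for $\re z>0$. By the Hermite--Biehler theorem, if a real
polynomial $E(z^2)+zO(z^2)$ has no zero with $\re z>0$, then each of $E$ and $O$
is zero or has only real zeros. Newton's inequalities now show that the two
sequences $(c_{2j})$ and $(c_{2j+1})$ are log-concave.

Take $x_*=\sqrt{c_{k-1}/c_{k+1}}$, and let $m_j$ be proportional to $c_jx_*^j$,
scaled so that $m_{k-1}=m_{k+1}=1$. Log-concavity gives $m_j\le1$ for
$j\not\equiv k\pmod2$, and (6.4) gives $m_k^2\ge1/(2n)$. Suppose that the
largest term with the parity of $k$ is $m_j$, where $j\ne k$. Its neighbor
$m_{j\pm2}$ on the side of $k$ is at least $m_k$, again by log-concavity. Hence
(6.4) gives $m_jm_k\le2n$. In all cases $m_j\le4n^2m_k$, and so
\[
\nu_{x_*}(|S|=k)\ge\frac1{4n^2(n+1)}.
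\tag{6.5}
\]

By (6.3), $|\log x_*|$ is polynomially bounded in the input size. Search the
polynomially many integer powers $x$ of $1+1/n$ in this range. One of them
satisfies (6.5) with an additional factor $e^{-1}$. Estimate each probability
$\nu_x(|S|=k)$ by sampling, with additive error a sufficiently small constant
times $\varepsilon/n^3$, and choose $x$ with the largest estimate. Both factors
in
\[
c_k=x^{-k}\,\nu_x(|S|=k)\,\per(I+xH)
\]
are then known to the required relative accuracy.
\end{proof}

Reversibility can be replaced by a lower bound on the probability of a mutual
pair at each vertex.

\begin{corollary}[nonreversible matrices]
Let $A$ be stochastic, and suppose that $\sum_{j\ne v}a_{vj}a_{jv}\ge\mu>0$ for
every $v$. Then $\per(I-A)$ can be approximated in time polynomial in the input
size, $1/\varepsilon$, and $1/\mu$.
\end{corollary}

\begin{proof}
Write $Z_U=\per(I-A)[U]$, and use (2.2) with $P=A$ and $s_C=(-1)^{|V(C)|}$. The
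integrand is nonnegative. Fix $v\in U$. For $j\notin U$, the event $F(v)=j$
contributes $a_{vj}Z_{U-v}$. For $j\in U-v$, the event that $F(v)=j$ and
$F(j)=v$ contributes
\[
2a_{vj}a_{jv}Z_{U-v-j}\ge a_{vj}a_{jv}Z_{U-v},
\]
by (2.3). These events are disjoint, so $Z_U\ge\mu Z_{U-v}$. Expanding along
the diagonal gives
\[
\per(I-A)\le\per\bigl((1+\delta)I-A\bigr)\le(1+\delta/\mu)^n\per(I-A).
\]
Take $\delta=\varepsilon\mu/(2n)$, and apply Theorem 1.3 to $B=-A/(1+\delta)$.
\end{proof}

\begin{remark}[exact evaluation]
Let $L$ be the Laplacian of a graph with adjacency matrix $W$. Attaching a
pendant edge of weight $x$ at $v$ changes its permanent to
$x\per(L+2xe_ve_v^{\mathsf T})$. By doing this at every vertex, an exact
algorithm for weighted Laplacians would evaluate $\per(zI-W)$ for all large
integers $z$. Interpolation would then give $\per W$, which is \#P-hard to
compute \cite{Valiant}.
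\end{remark}

\begin{remark}[the remaining case]
For irreducible stochastic $A$, identity (1.1) shows that $\per(I-A)>0$ exactly
when the support digraph has an even cycle. An FPRAS for all stochastic
matrices would therefore solve the even directed cycle problem. That problem is
in P \cite{RST,McCuaig}, but we do not know whether such an FPRAS exists.
\end{remark}

\section{Hardness beyond the threshold}

Fix a rational $\lambda>1$. Constants in this section may depend on $\lambda$.
Holyer \cite{Holyer} proved that deciding whether a cubic graph has a proper
$3$-edge-coloring is NP-complete. Let $\Gamma$ be a connected cubic graph with
$m$ edges, and let $W$ be the adjacency matrix of its line graph. Indices
$u,v$ now denote edges of $\Gamma$. The matrix $T=2I+W$ satisfies
\[
z^*Tz=\sum_{p\in V(\Gamma)}\Bigl|\sum_{u\ni p}z_u\Bigr|^2
\qquad(z\in\mathbb C^m),
\tag{7.1}
\]
and its eigenvalues lie in $[0,6]$. Put
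\[
\kappa=\frac{\lambda-1}4,\qquad\beta=\lambda+2\kappa,\qquad
K=\lambda I-\kappa W=\beta I-\kappa T.
\]
Then $I\preceq K\preceq\beta I$. With $N=m^5$ and $J_N$ the all-ones matrix,
define
\[
H=I+K\otimes\frac{J_N}N.
\tag{7.2}
\]
We first show that $\per H$ detects colorability, and then realize it
approximately as $\per(I-\lambda A)$. Repeating rows to turn a Gaussian integral
into a maximization problem is also the device behind the hardness results of
\cite{Meiburg,ENO}. Define
\[
\Psi(z)=\sum_u\log(1+|z_u|^2)-z^*K^{-1}z,
\qquad
\Psi_*=\max_{z\in\mathbb C^m}\Psi(z)\ge0.
\]

\begin{lemma}[Gaussian bounds]
One has
\[
e^{N\Psi_*}\le\per H\le\bigl(N(1+\beta)\bigr)^me^{N\Psi_*}.
\tag{7.3}
\]
\end{lemma}

\begin{proof}
Let $w$ be a circular complex Gaussian vector with covariance $K$. Expand
$\per H$ into principal subpermanents of $K\otimes J_N/N$ and apply Wick's
formula. This gives
\[
\per H=\E\prod_u\left(1+\frac{|w_u|^2}N\right)^N
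=\frac{N^m}{\pi^m\det K}\int_{\mathbb C^m}e^{N\Psi(z)}\,dz.
\]
Bound the integrand by $e^{N\Psi_*}e^{\Psi(z)}$. The same identity with $N=1$
evaluates the remaining normalized integral as $\per(I+K)$. This is at most
$\|I+K\|^m\le(1+\beta)^m$, proving the upper bound.

For the lower bound, let $z$ maximize $\Psi$. Translating the Gaussian gives
\[
\per H=\E\exp\Bigl(N\sum_u\log\bigl(1+|z_u+w_u/\sqrt N|^2\bigr)
-Nz^*K^{-1}z-2\sqrt N\,\re(z^*K^{-1}w)\Bigr).
\]
The function $\log(1+|\cdot|^2)$ is subharmonic, and each $w_u$ is rotation
invariant. The exponent therefore has mean at least $N\Psi(z)$. Apply Jensen's
inequality.
\end{proof}

\begin{lemma}[coloring gap]
Let $\psi_*=\log\beta-1+1/\beta$. If $\Gamma$ is $3$-edge-colorable, then
$\Psi_*=m\psi_*$. Otherwise $\Psi_*\le m\psi_*-c/m^2$, where $c>0$ depends only
on $\lambda$.
\end{lemma}

\begin{proof}
The function $\psi(r)=\log(1+r^2)-r^2/\beta$ on $[0,\infty)$ tends to $-\infty$
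at infinity. It has a unique, nondegenerate maximum $\psi_*$ at
$r_0=\sqrt{\beta-1}>0$. Since $K^{-1}\succeq I/\beta+\kappa T/\beta^2$,
\[
\Psi(z)\le\sum_u\psi(|z_u|)-\frac\kappa{\beta^2}z^*Tz\le m\psi_*.
\tag{7.4}
\]
Let $\omega=e^{2\pi i/3}$. A proper coloring $\chi$ with values in $\{0,1,2\}$
gives a vector $z_u=r_0\omega^{\chi(u)}$. By (7.1), $Tz=0$, and equality holds
throughout (7.4).

Conversely, suppose that $\Psi(z)\ge m\psi_*-\eta$, with $\eta$ sufficiently
small. By (7.4) and (7.1), each $|z_u|$ equals $r_0+O(\sqrt\eta)$, and the sum
of the three coordinates at each vertex is $O(\sqrt\eta)$. The same bound holds
for the corresponding sum of the unit numbers $\zeta_u=z_u/|z_u|$. For adjacent
edges $u,v$, it follows that $|\zeta_u+\zeta_v|=1+O(\sqrt\eta)$, and hence
\[
\zeta_u/\zeta_v=\omega^{\pm1}+O(\sqrt\eta).
\tag{7.5}
\]
Rotate $z$ so that one $\zeta_u$ equals $1$. The line graph is connected, so
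every $\zeta_u$ is within $O(m\sqrt\eta)$ of a cube root of unity. If
$\eta=c/m^2$ with $c$ small enough, then (7.5) shows that adjacent edges have
different nearest cube roots. These roots form a proper coloring.
\end{proof}

Lemmas 7.1 and 7.2 give
\[
\log\per H-Nm\psi_*\;
\begin{cases}
\ \ge0,&\Gamma\text{ is $3$-edge-colorable},\\
\ \le-cm^3+O(m\log m),&\text{otherwise}.
\end{cases}
\tag{7.6}
\]
Thus an estimate of $\per H$ within any fixed factor decides colorability for
all sufficiently large $m$. The matrix $H$ is real and positive definite. Its
diagonal entries exceed $1$, and its off-diagonal absolute row sums are at most
$\lambda+4\kappa=2\lambda-1$. Choosing $\lambda\le1+\gamma/2$ proves the
hardness assertion of Theorem 1.2.

It remains to construct the reversible matrix. Put
\[
d=mN,\qquad M=\lceil200N(\lambda md)^2\rceil.
\]
For each edge $u$ of $\Gamma$, take a set $L_u$ of $N$ states and a set $R_u$ of
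$M$ states. Define the transition matrix $A$ as follows. From $R_u$, move to a
uniform state of $L_u$. From $L_u$, move with probability $1/\lambda$ to a
uniform state of $R_u$, and otherwise to a uniform state in the union of the
four sets $L_v$ with $v$ adjacent to $u$. The matrix $A$ has zero diagonal and
polynomial size. It is reversible for the weights $1$ on each $L_u$ and
$N/(\lambda M)$ on each $R_u$.

\begin{lemma}[eliminating the auxiliary states]
One has
\[
\tfrac12\per H\le\per(I-\lambda A)\le\tfrac32\per H.
\tag{7.7}
\]
\end{lemma}

\begin{proof}
For $x\in\mathbb C^m$, put
\[
H(x)=I+\bigl(\lambda\diag(x)-\kappa W\bigr)\otimes\frac{J_N}N,
\qquad f(x)=\per H(x).
\]
Then $f(1,\ldots,1)=\per H$, and $f$ has degree at most $N$ in each variable.
Define a linear functional on polynomials by
\[
\Lambda\Bigl(\prod_ux_u^{k_u}\Bigr)
=\prod_u\frac{M(M-1)\cdots(M-k_u+1)}{M^{k_u}}.
\]

Consider a permutation that contributes to $\per(I-\lambda A)$. Each
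$r\in R_u$ is either fixed, with weight $1$, or lies on a path $i\to r\to j$
with $i,j\in L_u$, possibly equal. Such a path has weight $\lambda/(MN)$.
Replace each of these paths by a marked arc $i\to j$. The result is a
permutation of $\bigcup_uL_u$. Its unmarked arcs are loops of weight $1$ or arcs
of weight $-\kappa/N$ between adjacent classes. If there are $k_u$ marked arcs
in $L_u$, their intermediate states can be restored in
$M(M-1)\cdots(M-k_u+1)$ ways. In the expansion of $f$, a marked arc corresponds
to the term $\lambda x_u/N$. Therefore
\[
\per(I-\lambda A)=\Lambda f.
\tag{7.8}
\]

We estimate $\Lambda f$ by expanding $f$ about $(1,\ldots,1)$. Put
$\rho=1/(\lambda d)$, and suppose that all $|x_u-1|\le\rho$. Then
$\|H(x)-H\|\le1/d$. Since $H\succeq I$, we can write $H(x)=H^{1/2}XH^{1/2}$ with
$\|X\|\le1+1/d$. For every matrix $Y$ of order $d$,
\[
\per Y=\langle Y^{\otimes d}\xi,\xi\rangle,
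\qquad
\xi=\frac1{\sqrt{d!}}\sum_{\pi\in S_d}e_{\pi(1)}\otimes\cdots\otimes e_{\pi(d)}.
\]
Consequently
\[
|f(x)|\le\|X\|^d\,\bigl\|(H^{1/2})^{\otimes d}\xi\bigr\|^2\le e\per H.
\]
By Cauchy's estimate, the coefficient of $\prod_u(x_u-1)^{j_u}$ in $f$ has
modulus at most $e\rho^{-\sum_uj_u}\per H$.

In one variable, let $\mu_j=\Lambda((x-1)^j)$. Checking monomials shows that
$\Lambda((x-1)p)=-\Lambda(xp')/M$ for every polynomial $p$. Hence
\[
\mu_0=1,\qquad\mu_1=0,\qquad\mu_{j+1}=-\frac jM(\mu_j+\mu_{j-1}).
\]
Put $\tau=\sqrt{2N/M}\le\rho/(10m)$. Induction gives $|\mu_j|\le\tau^j$ for
$j\le N$. Since $\Lambda$ factors over the variables,
\[
|\Lambda f-\per H|
\le e\per H\left[\left(1-\frac\tau\rho\right)^{-m}-1\right]
\le\frac e9\per H<\frac12\per H.
\]
Together with (7.8), this proves (7.7).
\end{proof}

By (7.7), $\per(I-\lambda A)$ is positive, and an estimate of it within a factor
of $2$ determines $\per H$ within a factor of $4$. By (7.6), this decides
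whether $\Gamma$ is $3$-edge-colorable, apart from finitely many graphs that can
be checked directly. Theorem 1.1 follows. \hfill$\square$

\end{document}
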